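\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\cqed}{\renewcommand{\qedsymbol}{$\lrcorner$}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MWIS}{\textsc{MWIS}}

\title{Maximum Weight Independent Set on $P_t$-free graphs:\\
$n^{\Oh(\log n)}$ time in general, polynomial time for bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every fixed $t$, \textsc{Maximum Weight Independent Set} can be solved in time $n^{\Oh(d+1)}$ on $n$-vertex graphs of VC-dimension $d$ that have no induced path on $t$ vertices.
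Since $d\leq\log_2 n$, this gives time $n^{\Oh(\log n)}$ on all $P_t$-free graphs, improving the $n^{\Oh(\log^2 n)}$ bound of Pilipczuk, Pilipczuk, and Rz\k{a}\.zewski.
It also gives polynomial time on $P_t$-free graphs of bounded clique number for every $t$, which was known for $t\leq 7$.
The main step is to show that every family of suitably interlinked connected sets has a hitting set that avoids the optimum solution and is described by $\Oh(d+1)$ vertices.
Polynomial-time solvability on all $P_t$-free graphs remains open for $t\geq 7$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The input to \textsc{Maximum Weight Independent Set} (\MWIS) is a finite simple graph with nonnegative rational weights on the vertices, and the task is to find a heaviest set of pairwise non-adjacent vertices.
A graph is \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$.
By a result of Alekseev~\cite{Alekseev}, \MWIS{} is NP-hard on $H$-free graphs whenever some component of $H$ is neither a path nor a subdivided claw.
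The remaining cases are conjectured to be polynomial-time solvable (see~\cite{GLMPPR}), and the most studied of them is $H=P_t$, the path on $t$ vertices.

Polynomial-time algorithms were found for $t=5$ by Lokshtanov, Vatshelle, and Villanger~\cite{LVV}, and for $t=6$ by Grzesik, Klimo\v{s}ov\'a, Pilipczuk, and Pilipczuk~\cite{GKPP}.
The latter paper asks about longer paths, and points out that its tools already fail for $t=7$.
Progress since then has gone in two directions.

The first direction is quasipolynomial time.
Gartland and Lokshtanov~\cite{GL} solved the problem in time $n^{\Oh(\log^3 n)}$ for every fixed $t$.
Pilipczuk, Pilipczuk, and Rz\k{a}\.zewski~\cite{PPR} improved this to $n^{\Oh(\log^2 n)}$, which is the best bound we know of for any $t\geq 7$.
Time $n^{\Oh(\log n)}$ is known for some disconnected forbidden graphs, such as $kP_6$; see~\cite{GLMN,NR}.

The second direction is polynomial time under a further restriction.
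Brandst\"adt and Mosca~\cite{BM} handled triangle-free $P_7$-free graphs.
Chudnovsky, Czy\.zewska, Kluk, Pilipczuk, and Rz\k{a}\.zewski~\cite{CCKPR} handled $P_7$-free graphs of bounded clique number, for a wider class of problems.
For arbitrary $t$, Chudnovsky and Rz\k{a}\.zewski~\cite{CR} recently gave a polynomial-time algorithm for graphs that also exclude a fixed induced biclique; their result covers subdivided claws as well.

\paragraph*{Our contribution.}
We advance both directions with one algorithm.
A set $X$ of vertices is \emph{shattered} if each of its subsets equals $N(y)\cap X$ for some vertex $y$.
The \emph{VC-dimension} of a graph is the largest size of a shattered set.

\begin{theorem}\label{thm:main}
For every fixed $t$, \MWIS{} can be solved in time $n^{\Oh(d+1)}$ on $n$-vertex $P_t$-free graphs of VC-dimension $d$.
\end{theorem}

The algorithm is deterministic.
Throughout, the $\Oh(\cdot)$ notation hides dependence on $t$, and running times omit a factor polynomial in the encoding length of the weights.
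Shattering a set of size $d$ takes $2^d$ distinct vertices, so $d\leq \log_2 n$ and we get the following.

\begin{theorem}\label{thm:quasi}
For every fixed $t$, \MWIS{} can be solved in time $n^{\Oh(\log n)}$ on $P_t$-free graphs.
\end{theorem}

A graph is \emph{split} if its vertex set is the union of a clique and an independent set, and \emph{co-bipartite} if its vertex set is the union of two cliques.
Excluding a path together with one graph of each of these kinds bounds the VC-dimension (Lemma~\ref{lem:vc}), which yields our third result.

\begin{theorem}\label{thm:poly}
Fix an integer $t$, a split graph $H_1$, and a co-bipartite graph $H_2$.
Then \MWIS{} can be solved in polynomial time on graphs that are $P_t$-free, $H_1$-free, and $H_2$-free.
In particular, for every $t$ it can be solved in polynomial time on $P_t$-free graphs of bounded clique number.
\end{theorem}

These results fall short of the conjecture: we do not obtain polynomial time on all $P_7$-free graphs.
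Nor does Theorem~\ref{thm:main} contain the results of~\cite{GKPP} or~\cite{CR}, since the classes treated there have unbounded VC-dimension.
Section~\ref{sec:conc} isolates the statement that would close the gap.

As in~\cite{LVV,GKPP}, we enumerate a family of vertex sets and run dynamic programming over it.
The dynamic program is a variant of the container algorithm of Abrishami, Chudnovsky, Pilipczuk, Rz\k{a}\.zewski, and Seymour~\cite{ACPRS} (see also~\cite{CMPPR}), from which we take the use of tie-breaking to glue partial solutions.
Other ideas also have earlier sources.
The algorithm of~\cite{PPR} rests on the existence of a vertex whose neighborhood meets a constant fraction of suitably sampled induced paths.
Bousquet, Lagoutte, and Thomass\'e~\cite{BLT} combined linear programming duality with VC-dimension to separate cliques from independent sets.
Hitting families of pairwise touching sets is the theme of the bramble duality of Seymour and Thomas~\cite{ST}; related hitting lemmas for sets of bounded size appear in the work of Hajebi and Spirkl~\cite{HS} and of Nikabadi and Rz\k{a}\.zewski~\cite{NR}.
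The new parts are a fixed-point argument that keeps the hitting set away from the solution (Lemma~\ref{lem:linkage}), and an extremal argument showing that unions of constantly many such sets suffice (Lemma~\ref{lem:propagation}).

\paragraph*{Organization.}
Section~\ref{sec:prelims} fixes notation and states the two classical theorems we use.
Section~\ref{sec:over} reduces Theorem~\ref{thm:main} to two independent statements and outlines their proofs.
After some short lemmas in Section~\ref{sec:toolbox}, we prove these statements in Sections~\ref{sec:hitting} and~\ref{sec:solving}.

\section{Preliminaries}\label{sec:prelims}

\paragraph*{Notation.}
We write $[k]=\{1,\ldots,k\}$, and we assume that the graph $G$ at hand has $n\geq 2$ vertices and that $t\geq 2$.
The set of neighbors of a vertex $v$ is $N(v)$.
For $X\subseteq V(G)$, the set $N(X)$ consists of the vertices outside $X$ that have a neighbor in $X$, and $N[X]=X\cup N(X)$.
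A vertex set is \emph{connected} if it is nonempty and induces a connected subgraph.
The \emph{components} of a set are its maximal connected subsets.
Two sets \emph{touch} if they intersect or are joined by an edge.
A set \emph{hits} a family if it intersects each of its members.
Shortest paths are induced, so in a $P_t$-free graph every shortest path in an induced subgraph has fewer than $t$ vertices.

Let $I$ be an inclusion-wise maximal independent set.
A vertex set $X$ is \emph{$I$-free} if $X\cap I=\emptyset$, and \emph{closed} if $N(X)$ is $I$-free.

\begin{observation}\label{obs:closed}
Every nonempty closed set contains a vertex of $I$.
\end{observation}
\begin{proof}
Let $X$ be closed and $u\in X$.
By maximality, $I$ contains $u$ or a neighbor of $u$.
This vertex of $I$ is not in $N(X)$, so it is in $X$.
\end{proof}

\paragraph*{Loads and sampling.}
For a probability distribution $\nu$ on $V(G)$, the \emph{$\nu$-load} of a vertex $y$ is $\nu(N(y))$.
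We use the uniform convergence theorem of Vapnik and Chervonenkis, applied to the set system of neighborhoods.

\begin{proposition}[\cite{VC}]\label{prop:sample}
For every $\gamma>0$ there is an integer $c(\gamma)$ with the following property.
Let $G$ have VC-dimension $d$ and let $\nu$ be a probability distribution on $V(G)$.
Then there is a nonempty sequence of at most $c(\gamma)\cdot(d+1)$ vertices, with repetitions allowed, such that for every vertex $y$ the fraction of entries lying in $N(y)$ differs from $\nu(N(y))$ by at most $\gamma$.
\end{proposition}

\paragraph*{Fixed points.}
The following theorem is used only in the analysis; the algorithm never computes a fixed point.

\begin{proposition}[Kakutani~\cite{Kakutani}]\label{prop:kakutani}
Let $\Delta\subseteq\mathbb{R}^k$ be nonempty, compact, and convex.
Let $\Phi$ assign to each $x\in\Delta$ a nonempty convex set $\Phi(x)\subseteq\Delta$, so that $\{(x,x')\colon x'\in\Phi(x)\}$ is topologically closed.
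Then $x\in\Phi(x)$ for some $x\in\Delta$.
\end{proposition}

\section{Overview}\label{sec:over}

\subsection{Rich families}

Let $I$ be an optimum solution.
If we knew an $I$-free set $Z$, we could solve the components of $V(G)\setminus Z$ separately.
So we would like to enumerate a small family that contains enough $I$-free separators.

We cannot afford to cover all of them.
Join two vertices by $k$ internally disjoint paths, each with two internal vertices.
This graph is $P_7$-free.
Selecting one internal vertex on each path gives an independent set, and the other $k$ internal vertices form a minimal separator.
The $2^k$ selections require $2^k$ different $I$-free supersets of these separators.
We therefore ask for less, namely for $I$-free sets that hit families of the following kind.

\begin{definition}\label{def:linked}
Let $I$ be a maximal independent set and let $m$ be a positive integer.
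A family $\Bb$ of connected sets, each with at least two vertices, is \emph{$m$-linked} (with respect to $I$) if there are closed sets $O_1,\ldots,O_m$, possibly empty, such that
\begin{itemize}
\item $O_i$ and $O_j$ do not touch for $i\neq j$, and
\item $K\cup O_j\cup K'$ is connected for all $K,K'\in\Bb$ and $j\in[m]$.
\end{itemize}
\end{definition}

Two cases will matter.
In the first, all the sets $O_j$ are empty, which means that the members of $\Bb$ pairwise touch.
In the second, the sets $O_j$ are connected, and every member of $\Bb$ touches all of them.

\begin{definition}\label{def:rich}
A family $\Ff$ of vertex sets is \emph{$m$-rich} if it contains $N(v)$ for every vertex $v$, and for every maximal independent set $I$ and every family $\Bb$ that is $m$-linked with respect to $I$, some $I$-free member of $\Ff$ hits $\Bb$.
\end{definition}

Theorem~\ref{thm:main} is the combination of the next two statements.
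The second one holds in all graphs.

\begin{theorem}\label{thm:rich}
Fix $t$. Given a $P_t$-free graph of VC-dimension $d$, one can compute a $64t^4$-rich family of size $n^{\Oh(d+1)}$ in time $n^{\Oh(d+1)}$.
\end{theorem}

\begin{theorem}\label{thm:dp}
Given a weighted graph and an $m$-rich family $\Ff$, one can solve \MWIS{} in time $(n+|\Ff|)^{\Oh(m)}$.
\end{theorem}

\subsection{Finding hitting sets}

To prove Theorem~\ref{thm:rich}, we take a random walk through the members of a linked family and cut it into short segments.
Since the graph is $P_t$-free, two independent segments touch with constant probability.
Hence some member contains a vertex of high load with respect to the distribution of vertices on a segment.
We need more than this: every member should contain a vertex of high load, while all vertices of $I$ should have low load.

Both requirements are met at an equilibrium of a game.
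One player steers the walk toward the members with the smallest loads.
The other picks the vertices of $I$ that see the walk most often, and adds load to their neighbors.
In the resulting distribution, the vertices above a load threshold form an $I$-free hitting set, and a sample of $\Oh(d+1)$ vertices suffices to describe such a set.

\subsection{Forgetting old separators}

When we cut the graph repeatedly, the boundary of the current region collects vertices from more and more members of $\Ff$.
To prove Theorem~\ref{thm:dp}, we show that unions of $2m+1$ members are enough.

Suppose that dynamic programming over these unions fails.
We descend $m$ times into a region where it fails, each time through a minimal separator covered by two members of $\Ff$, and each time choosing the region as small as possible.
The sides left behind are pairwise non-touching closed sets $O_1,\ldots,O_m$.
Applying richness once in each of the two cases above, we find a smaller region that was available at one of the $m$ steps, a contradiction.

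\section{Toolbox}\label{sec:toolbox}

We start with the form in which we use the absence of long induced paths.

\begin{lemma}[Chain Lemma]\label{lem:chain}
Let $X_1,\ldots,X_{2t}$ be connected sets in a $P_t$-free graph such that $X_i$ touches $X_{i+1}$ for all $i<2t$.
Then $X_i$ touches $X_k$ for some $i,k$ with $k\geq i+3$.
\end{lemma}
\begin{proof}
Suppose not.
The union of the sets is connected, so it contains an induced path $(u_0,\ldots,u_q)$ with $u_0\in X_1$ and $u_q\in X_{2t}$.
We have $q\geq 1$, as $X_1$ and $X_{2t}$ are disjoint.
Choose indices $i_0,\ldots,i_q$ with $u_h\in X_{i_h}$ for all $h$, where $i_0=1$ and $i_q=2t$.
Consecutive indices differ by at most $2$.
Hence $2q\geq 2t-1$, so the path has more than $t$ vertices, a contradiction.
\end{proof}

\paragraph*{Cuts.}
A \emph{cut} of a vertex set $D$ is an ordered pair $(A,B)$ of non-touching connected subsets of $D$ with $N(A)\cap D=N(B)\cap D$.
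This common set $S$ is the \emph{separator} of the cut.
Note that $A$ and $B$ are distinct components of $D\setminus S$, and that $(B,A)$ is a cut as well.
The next lemma is the standard way to obtain a minimal separator.

\begin{lemma}\label{lem:cut}
Let $K$ and $K'$ be non-touching connected subsets of $D$.
Then $D$ has a cut $(A,B)$ with $K\subseteq A$ and $K'\subseteq B$ whose separator is contained in $N(K)\cap D$.
\end{lemma}
\begin{proof}
Let $B$ be the component of $D\setminus N[K]$ that contains $K'$, and let $S=N(B)\cap D$.
Then $S\subseteq N(K)$, and $B$ is a component of $D\setminus S$.
Let $A$ be the component of $D\setminus S$ that contains $K$; it differs from $B$.
Clearly $N(A)\cap D\subseteq S$.
Conversely, every vertex of $S$ lies outside $A$ and has a neighbor in $K\subseteq A$.
\end{proof}

\paragraph*{Bounding the VC-dimension.}
The following fact is known (see~\cite{BLLPT}); we include the short argument.
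Paths are bipartite, and complete graphs are both split and co-bipartite, so it shows that Theorem~\ref{thm:poly} follows from Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:vc}
Let $H_0$ be bipartite, $H_1$ split, and $H_2$ co-bipartite.
The graphs that are $H_i$-free for all $i\in\{0,1,2\}$ have bounded VC-dimension.
\end{lemma}
\begin{proof}
Call a set \emph{homogeneous} if it is a clique or is independent.
Suppose each $H_i$ has at most $h$ vertices.
By Ramsey's theorem there is $q$ such that any $q$ vertices include a homogeneous set of size $h$.
Moreover, a sufficiently large shattered set contains a homogeneous set $A$ of size $(h+q)2^q$.

Partition $A$ into blocks $A_S$ of size $h+q$, indexed by the subsets $S\subseteq[q]$.
For $i\in[q]$ choose a vertex $y_i$ with $N(y_i)\cap A=\bigcup_{S\ni i}A_S$.
The vertices $y_i$ are distinct, so $h$ of them form a homogeneous set $Y$.
For every $Y'\subseteq Y$, at least $h$ vertices of $A\setminus Y$ have neighborhood exactly $Y'$ in $Y$.
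Hence $Y\cup A$ induces a copy of $H_0$ if $Y$ and $A$ are both independent, of $H_2$ if both are cliques, and of $H_1$ otherwise.
\end{proof}

\section{Hitting linked families}\label{sec:hitting}

In this section $G$ is a $P_t$-free graph, and we set
\[
m=64t^4,\qquad \Lambda=2tm,\qquad \eps=\frac{4}{m(1+\Lambda)}.
\]

\subsection{Separating a linked family from an independent set}

\begin{lemma}[Linkage Lemma]\label{lem:linkage}
Let $I$ be a maximal independent set in $G$, and let $\Bb$ be a nonempty family that is $m$-linked with respect to $I$.
Then there is a probability distribution $\nu$ on $V(G)$ such that
\begin{enumerate}[(a)]
\item every vertex of $I$ has $\nu$-load at most $\eps/2$, and
\item every member of $\Bb$ contains a vertex of $\nu$-load at least $\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $O_1,\ldots,O_m$ be as in Definition~\ref{def:linked}.
For $K,K'\in\Bb$ and $j\in[m]$, fix a shortest path $Q_j(K,K')$ from $K$ to $K'$ in $G[K\cup O_j\cup K']$.
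It is a single vertex if $K$ and $K'$ intersect.
Its internal vertices, if there are any, belong to $O_j$.

Consider a tuple $\tau=(K^-,i,K,j,K^+)$ with $K^-,K,K^+\in\Bb$ and $i,j\in[m]$.
Let $x$ be the last vertex of $Q_i(K^-,K)$ and let $x'$ be the first vertex of $Q_j(K,K^+)$; both lie in $K$.
We define three sets.
\begin{itemize}
\item If $x\neq x'$, then $P(\tau)$ is the vertex set of a fixed shortest path from $x$ to $x'$ in $G[K]$.
If $x=x'$, then $P(\tau)$ consists of $x$ and a fixed neighbor of $x$ in $K$, which exists because $K$ is connected and $|K|\geq 2$.
\item $L(\tau)$ is the set of internal vertices of $Q_j(K,K^+)$.
\item The \emph{segment} of $\tau$ is $X(\tau)=P(\tau)\cup L(\tau)$.
\end{itemize}
Thus $P(\tau)$ is a connected subset of $K$ with $2\leq|P(\tau)|\leq t$, we have $L(\tau)\subseteq O_j$, and $X(\tau)$ is connected and has at most $2t$ vertices.
Furthermore, the segments of $(K_0,j_0,K_1,j_1,K_2)$ and $(K_1,j_1,K_2,j_2,K_3)$ always touch: the path $Q_{j_1}(K_1,K_2)$ ends in the second segment, and all its other vertices lie in the first one.

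Let $\rho$ be a probability distribution on $\Bb$.
Draw a random tuple $\tau$ with independent entries, where $K^-,K,K^+$ follow $\rho$ and $i,j$ are uniform in $[m]$.
Write $P,L,X$ for the resulting random sets.
Let $\mu_\rho$ be the distribution of a uniformly random vertex of $X$.
Since $|X|\leq 2t$, every vertex $y$ satisfies
\begin{equation}\label{eq:mu}
\frac{1}{2t}\Pr[y\text{ has a neighbor in }X]\ \leq\ \mu_\rho(N(y))\ \leq\ \Pr[y\text{ has a neighbor in }X].
\end{equation}
For $v\in I$, put
\[
f_\rho(v)=\Pr[v\text{ has a neighbor in }P].
\]

\begin{claim}\label{cl:dense}
For every $\rho$, some member of the support of $\rho$ contains a vertex of $\mu_\rho$-load at least $4/m$.
\end{claim}
\begin{proof}
Draw $K_0,\ldots,K_{2t+1}$ from $\rho$ and $j_0,\ldots,j_{2t}$ uniformly from $[m]$, all independently.
For $i\in[2t]$, let $X_i$ be the segment of $(K_{i-1},j_{i-1},K_i,j_i,K_{i+1})$.
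Each $X_i$ is distributed as $X$, and $X_i$ and $X_k$ are independent whenever $k\geq i+3$.
By the Chain Lemma, in every outcome at least one of these independent pairs touches.
There are fewer than $2t^2$ pairs.
So if $(P',L',X')$ is an independent copy of $(P,L,X)$, then $X$ touches $X'$ with probability at least $1/(2t^2)$.

If $X$ touches $X'$, then $P$ touches $X'$, or $P'$ touches $X$, or $L$ touches $L'$.
The first two events are equally likely.
The third has probability at most $1/m$, because distinct sets $O_j$ do not touch.
Therefore
\[
\Pr[P\text{ touches }X']\ \geq\ \frac12\left(\frac{1}{2t^2}-\frac1m\right)\ \geq\ \frac{1}{8t^2}.
\]
Fix a value $P_0$ of $P$ that has positive probability and touches $X'$ with probability at least $1/(8t^2)$.
It is contained in a member of the support of $\rho$.
As $P_0$ is connected and has at least two vertices, whenever it touches $X'$, one of its vertices has a neighbor in $X'$.
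As $|P_0|\leq t$, some $y\in P_0$ has a neighbor in $X'$ with probability at least $1/(8t^3)$.
By~\eqref{eq:mu}, we get $\mu_\rho(N(y))\geq 1/(16t^4)=4/m$.
\cqed\end{proof}

\begin{claim}\label{cl:light}
For every $\rho$ and every $v\in I$, we have $\mu_\rho(N(v))\leq f_\rho(v)+1/m$.
\end{claim}
\begin{proof}
The sets $O_j$ are closed, so if $v$ has a neighbor in $O_j$, then $v\in O_j$.
They are also disjoint, so this happens for at most one index $j$.
Hence $v$ has a neighbor in $L$ with probability at most $1/m$, and the claim follows from~\eqref{eq:mu}.
\cqed\end{proof}

We now choose $\rho$.
Let $\Delta$ be the set of pairs $(\rho,\pi)$, where $\rho$ is a probability distribution on $\Bb$ and $\pi$ is a probability distribution on $I$.
This is a product of two simplices.
For $(\rho,\pi)\in\Delta$ and $K\in\Bb$, put
\[
g_{\rho,\pi}(K)=\max_{y\in K}\ \bigl(\mu_\rho(N(y))+\Lambda\cdot\pi(N(y))\bigr).
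\]
Let $\Phi(\rho,\pi)$ consist of the pairs $(\rho',\pi')\in\Delta$ such that $\rho'$ is supported on minimizers of $g_{\rho,\pi}$ and $\pi'$ is supported on maximizers of $f_\rho$.
This set is nonempty and convex.
The values $\mu_\rho(N(y))$ and $f_\rho(v)$ are polynomials in the coordinates of $\rho$, so $g_{\rho,\pi}(K)$ and $f_\rho(v)$ depend continuously on $(\rho,\pi)$.
It follows that the graph of $\Phi$ is topologically closed.
By Proposition~\ref{prop:kakutani}, there is a pair with $(\rho,\pi)\in\Phi(\rho,\pi)$, which we fix.

We use two properties of this pair.
First, a lower bound on $g_{\rho,\pi}(K)$ for one $K$ in the support of $\rho$ is valid for all $K\in\Bb$.
Second, every vertex of $I$ has $\pi$-load $0$, since $I$ is independent.

\medskip
\noindent\textbf{Case 1:} $f_\rho(v)\leq 1/m$ for all $v\in I$.
Let $\nu=(\mu_\rho+\Lambda\pi)/(1+\Lambda)$.
By Claim~\ref{cl:light}, every vertex of $I$ has $\nu$-load at most $(2/m)/(1+\Lambda)=\eps/2$.
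By Claim~\ref{cl:dense}, we have $g_{\rho,\pi}(K)\geq 4/m$ for some $K$ in the support of $\rho$, and hence for all $K\in\Bb$.
So every member contains a vertex of $\nu$-load at least $(4/m)/(1+\Lambda)=\eps$.

\medskip
\noindent\textbf{Case 2:} $f_\rho(v)>1/m$ for some $v\in I$.
Then this inequality holds on the whole support of $\pi$, so
\[
\frac1m\ <\ \sum_{v\in I}\pi(v)f_\rho(v)\ \leq\ \mathbb{E}\Bigl[\,\sum_{y\in P}\pi(N(y))\Bigr].
\]
As $|P|\leq t$, some member $K$ of the support of $\rho$ contains a vertex of $\pi$-load at least $1/(tm)$.
Thus $g_{\rho,\pi}(K)\geq\Lambda/(tm)=2$ for this $K$, and hence for all $K\in\Bb$.
Since $\mu_\rho$-loads are at most $1$, every member contains a vertex of $\pi$-load at least $1/\Lambda\geq\eps$.
So we can take $\nu=\pi$.
\end{proof}

\subsection{Enumerating a rich family}

\begin{proof}[Proof of Theorem~\ref{thm:rich}]
We first compute $d$ by testing vertex sets in order of increasing size.
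Subsets of shattered sets are shattered, so we can stop after size $d+1$.

Let $s=c(\eps/5)\cdot(d+1)$, where $c(\cdot)$ is given by Proposition~\ref{prop:sample}.
For a nonempty sequence $a$ of vertices, let $Z(a)$ be the set of those vertices $y$ for which the fraction of entries of $a$ lying in $N(y)$ is at least $3\eps/4$.
Let $\Ff$ consist of all sets $N(v)$, and of the sets $Z(a)$ for all sequences $a$ of length at most $s$.
As $\eps$ depends only on $t$, the size of $\Ff$ and the time needed to compute it are $n^{\Oh(d+1)}$.

Let $I$ be a maximal independent set and let $\Bb$ be $m$-linked with respect to $I$.
If $\Bb$ is empty, then $N(v)$ for any $v\in I$ is an $I$-free set that hits it.
Otherwise, take $\nu$ from the Linkage Lemma, and let $a$ be the sequence given by Proposition~\ref{prop:sample} for $\nu$ and $\gamma=\eps/5$.
Since $\eps/2+\eps/5<3\eps/4$, the set $Z(a)$ is $I$-free.
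Since $\eps-\eps/5>3\eps/4$, it contains every vertex of $\nu$-load at least $\eps$, so it hits $\Bb$.
\end{proof}

\section{Solving by cutting}\label{sec:solving}

In this section $G$ is an arbitrary graph, $m$ is a positive integer, and $\Ff$ is an $m$-rich family in $G$.
Given a maximal independent set $I$, we say that a vertex set has \emph{rank at most $k$} if it is contained in the union of at most $k$ members of $\Ff$, each of which is $I$-free.
Such a set is itself $I$-free.
The empty set has rank at most $0$, and $N(v)$ has rank at most $1$ for every $v\in I$.

\subsection{Propagating solved sets}

The next lemma is purely combinatorial.
In its application, a set will count as solved if the dynamic program has found the intersection of $I$ with it.

\begin{lemma}[Propagation Lemma]\label{lem:propagation}
Let $I$ be a maximal independent set.
Suppose that some vertex sets are declared \emph{solved}, so that the following conditions hold.
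\begin{description}
\item[(S1)] Every subset of a solved set is solved.
\item[(S2)] The set $\{v\}$ is solved for every $v\in I$.
\item[(S3)] If $D,Z\subseteq V(G)$, the set $N(D)\cup Z$ has rank at most $2m+1$, and all components of $D\setminus Z$ are solved, then $D$ is solved.
\end{description}
Then $V(G)$ is solved.
\end{lemma}
\begin{proof}
Suppose that $V(G)$ is unsolved.
By (S1), supersets of unsolved sets are unsolved.
By (S2) and Observation~\ref{obs:closed}, every unsolved closed connected set has at least two vertices.
Call a cut $(A,B)$ \emph{good} if $A$ is unsolved and the separator of the cut has rank at most $2$.

We construct unsolved sets $V(G)=D_0\supseteq D_1\supseteq\cdots\supseteq D_m$ such that $N(D_j)$ has rank at most $2j$.
Suppose that $j\in[m]$ and $D_{j-1}$ has been constructed.
This set is nonempty and closed, so it contains some $v\in I$.
By (S3), the set $D_{j-1}\setminus N(v)$ has an unsolved component $C$.
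The set $\{v\}$ is a solved component of $D_{j-1}\setminus N(v)$, so it does not touch $C$.
Lemma~\ref{lem:cut}, applied to $\{v\}$ and $C$, gives a cut of $D_{j-1}$ whose separator is contained in $N(v)$ and one of whose sides contains $C$.
Hence $D_{j-1}$ has a good cut.
\begin{center}
Let $(D_j,O_j)$ be a good cut of $D_{j-1}$ with $|D_j|$ minimum, and let $S_j$ be its separator.
\end{center}
Both $N(D_j)$ and $N(O_j)$ are contained in $N(D_{j-1})\cup S_j$, which has rank at most $2j$.
This completes the construction, and also shows that $O_j$ is closed.
For $i>j$ we have $O_i\subseteq D_j$, so the connected sets $O_1,\ldots,O_m$ are pairwise non-touching.

\begin{claim}\label{cl:inside}
Let $j\in[m]$. If a connected subset of $D_{j-1}$ intersects $D_j$ and does not touch $O_j$, then it is contained in $D_j$.
\end{claim}
\begin{proof}
Such a set avoids $S_j\subseteq N(O_j)$, and $D_j$ is a component of $D_{j-1}\setminus S_j$.
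\cqed\end{proof}

We now use richness for the first time, to free an unsolved set from one of the separators $S_j$.

\begin{claim}\label{cl:level}
There are an index $j\in[m]$ and an unsolved set $K\subseteq D_j$ such that $N(K)\cap D_{j-1}$ has rank at most $1$.
\end{claim}
\begin{proof}
Consider the family of all connected sets that have at least two vertices and touch each of $O_1,\ldots,O_m$.
It is $m$-linked, so it is hit by some $I$-free set $Z\in\Ff$.
The set $N(D_m)\cup Z$ has rank at most $2m+1$, so by (S3) there is an unsolved component $K_0$ of $D_m\setminus Z$.
As $N(K_0)\subseteq N(D_m)\cup Z$, the set $K_0$ is closed, and thus $|K_0|\geq 2$.

Let $K^*$ be the component of $V(G)\setminus Z$ that contains $K_0$.
It has at least two vertices and is not hit by $Z$, so there is $j\in[m]$ such that $K^*$ does not touch $O_j$.
Let $K$ be the component of $D_{j-1}\setminus Z$ that contains $K_0$.
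Then $K$ is unsolved and $N(K)\cap D_{j-1}\subseteq Z$.
Finally, $K_0\subseteq K\subseteq K^*$ and $K_0\subseteq D_j$, so Claim~\ref{cl:inside} gives $K\subseteq D_j$.
\cqed\end{proof}

Fix such $j$ and $K$.
We have $N(K)\subseteq N(D_{j-1})\cup(N(K)\cap D_{j-1})$, so $N(K)$ has rank at most $2j-1$.
The second use of richness splits $K$.

\begin{claim}\label{cl:two}
There are non-touching unsolved connected sets $K_1,K_2\subseteq K$ such that $N(K_1)\cap D_{j-1}$ has rank at most $2$.
\end{claim}
\begin{proof}
Let $\Bb$ be the family of all unsolved components of the sets $K\setminus Z$, where $Z$ ranges over the $I$-free members of $\Ff$.
The members of $\Bb$ are closed, so each has at least two vertices.
For every $I$-free $Z\in\Ff$, the set $N(K)\cup Z$ has rank at most $2j$, so by (S3) the set $K\setminus Z$ has an unsolved component.
Hence no $I$-free member of $\Ff$ hits $\Bb$.
As $\Ff$ is $m$-rich, $\Bb$ is not $m$-linked.
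In particular, it has two members $K_1,K_2$ that do not touch.
If $K_1$ is a component of $K\setminus Z$, with $Z\in\Ff$ being $I$-free, then $N(K_1)\cap D_{j-1}\subseteq(N(K)\cap D_{j-1})\cup Z$, and this set has rank at most $2$.
\cqed\end{proof}

By Lemma~\ref{lem:cut}, the set $D_{j-1}$ has a cut $(A_1,A_2)$ with $K_1\subseteq A_1$ and $K_2\subseteq A_2$, whose separator $S$ is contained in $N(K_1)\cap D_{j-1}$.
Both sides are unsolved and $S$ has rank at most $2$, so both $(A_1,A_2)$ and $(A_2,A_1)$ are good cuts of $D_{j-1}$.

Since $K_1\subseteq D_j$ and $O_j$ does not touch $D_j$, the set $O_j$ is disjoint from $S$.
Being connected, $O_j$ lies in a single component of $D_{j-1}\setminus S$.
Choose $i\in\{1,2\}$ so that $A_i$ is not this component.
Then $A_i$ does not touch $O_j$, and it contains $K_i\subseteq D_j$.
Claim~\ref{cl:inside} yields $A_i\subseteq D_j$.
The inclusion is strict, because $A_i$ is disjoint from $K_{3-i}\subseteq D_j$.
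This contradicts the minimality of $|D_j|$.
\end{proof}

\subsection{The dynamic program}

\begin{proof}[Proof of Theorem~\ref{thm:dp}]
Scale the weights to integers, number the vertices $v_1,\ldots,v_n$, and replace each weight $w(v_i)$ by $2^{n+1}w(v_i)+2^i$.
Now all weights are positive and distinct vertex sets have distinct weights.
The unique optimum $I$ for the new weights is a maximal independent set, and it is also optimal for the old weights.
We will use the following fact.
\begin{equation}\label{eq:local}
\text{If $C$ is closed, then $I\cap C$ is the heaviest independent subset of $C$.}
\end{equation}
Indeed, $I\setminus C$ has no neighbor in $C$, so a heavier independent subset of $C$ could replace $I\cap C$ in $I$.

Let $\Zz$ be the family of all unions of at most $2m+1$ members of $\Ff$, including the empty set.
For each $Z\in\Zz$ the algorithm stores an independent set $J(Z)\subseteq V(G)\setminus Z$.
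Initially, $J(Z)$ is the set of isolated vertices of $G-Z$.
The algorithm then runs $n|\Zz|+1$ rounds and outputs $J(\emptyset)$.
In one round, for every $Z\in\Zz$ and every component $C$ of $V(G)\setminus Z$, it replaces $J(Z)\cap C$ by the heaviest of the sets
\[
J(Z')\cap C,\qquad Z'\in\Zz,
\]
where the values $J(Z')$ are taken from the start of the round.
Distinct components do not touch, so $J(Z)$ remains independent.
The running time is polynomial in $n$ and $|\Zz|\leq(|\Ff|+1)^{2m+1}$, as required.

To prove correctness, consider the pairs $(Z,C)$ in which $Z\in\Zz$ is $I$-free and $C$ is a component of $V(G)\setminus Z$.
Such a pair is \emph{correct} at a given moment if $J(Z)\cap C=I\cap C$.
The set $C$ is closed, so by~\eqref{eq:local}, if $J(Z')\cap C=I\cap C$ for some $Z'\in\Zz$ at the start of a round, then $(Z,C)$ is correct at the end of that round.
In particular, a correct pair stays correct.
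There are at most $n|\Zz|$ pairs, so there is a round in which no new pair becomes correct.
Fix such a round, and let $J$ denote the table at its start.

Declare a vertex set $D$ solved if $J(Z)\cap D=I\cap D$ for some $Z\in\Zz$.
We check the conditions of the Propagation Lemma.
Condition (S1) is immediate.
For (S2), note that for $v\in I$ the pair $(N(v),\{v\})$ is correct from the beginning.

For (S3), let $D$ and $Z$ satisfy its assumptions, and choose an $I$-free set $Z^*\in\Zz$ that contains $N(D)\cup Z$.
Let $C$ be any component of $V(G)\setminus Z^*$ that intersects $D$.
Since $N(D)\cup Z\subseteq Z^*$, the set $C$ is contained in a component of $D\setminus Z$, so it is solved.
Hence $(Z^*,C)$ is correct at the end of the round.
By the choice of the round, it was already correct at the start.
Thus $J(Z^*)$ and $I$ agree on $D\setminus Z^*$.
Both are disjoint from $Z^*$, so they agree on $D$, and $D$ is solved.

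By the Propagation Lemma, $V(G)$ is solved, that is, $J(Z)=I$ for some $Z\in\Zz$.
Consequently, from the end of this round on, all pairs $(\emptyset,C)$ are correct, and the algorithm outputs $I$.
\end{proof}

Theorems~\ref{thm:rich} and~\ref{thm:dp} together prove Theorem~\ref{thm:main}, and with it Theorems~\ref{thm:quasi} and~\ref{thm:poly}.

\section{Conclusions}\label{sec:conc}

We have not settled whether \MWIS{} is polynomial-time solvable on all $P_t$-free graphs.
The VC-dimension enters our proof only through the sample size in Proposition~\ref{prop:sample}; neither the Linkage Lemma nor Section~\ref{sec:solving} depends on it.
By Theorem~\ref{thm:dp}, the conjecture for paths would follow from a positive answer to this question: is there, for each $t$, a constant $m$ such that an $m$-rich family of a $P_t$-free graph can be computed in polynomial time?

A positive answer would also separate cliques from independent sets.
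Let $I$ be a maximal independent set and let $K$ be a clique.
For every $u\in K\setminus I$, choose a neighbor $v_u\in I$.
The sets $\{u,v_u\}$ pairwise touch, and an $I$-free set that hits them must contain $K\setminus I$.
Since $|K\cap I|\leq 1$, an $m$-rich family $\Ff$ thus yields at most $(n+1)|\Ff|$ vertex sets such that, for any disjoint clique and independent set, one of these sets contains the former and avoids the latter.
Such families of polynomial size exist in $P_6$-free graphs (see~\cite{BLMP}) but not in all graphs~\cite{Goos}.
To our knowledge their existence in $P_7$-free graphs is open, and this seems the natural case to attack next.

\end{document}
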